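\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Conj}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathscr U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Linear independence of finite zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For odd $k\ge3$, the residues of $B_{p-k}/k$ modulo the primes $p$ form the
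finite zeta value $Z(k)$ of Kaneko and Zagier. We prove that
$Z(3),Z(5),\dots,Z(s)$ span a $\Q$-vector space of dimension at least
$\frac1{50}(s/\log s)^{2/3}$ when $s$ is large. A bound of the same order
holds along any set of primes of positive upper density. The proof uses
dilated Euler polynomials modulo $p$, a determinant which is divisible by
many primes, and a Wronskian estimate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Congruences which hold for all large primes can be viewed as identities in
the $\Q$-algebra
\[
\cA=\Big(\prod_p\F_p\Big)\Big/\Big(\bigoplus_p\F_p\Big).
\]
This algebra contains the \emph{finite multiple zeta values} of Kaneko and
Zagier (see \cite{Kaneko}), defined for integers $k_1,\dots,k_r\ge1$ by
\[
\zeta_\cA(k_1,\dots,k_r)=\Big(\sum_{0<m_1<\dots<m_r<p}
\frac1{m_1^{k_1}\cdots m_r^{k_r}}\bmod p\Big)_p .
\]
These elements vanish when $r=1$. The part of the Riemann zeta value
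$\zeta(k)$ is played instead by the \emph{finite zeta value}
\[
Z(k)=\Big(\frac{B_{p-k}}k\bmod p\Big)_p\qquad(k\ge2),
\]
where $B_n$ is the $n$-th Bernoulli number. It is zero for even $k$, and it
appears in depth two through the formula
$\zeta_\cA(a,b)=(-1)^b\binom{a+b}aZ(a+b)$ of Hoffman \cite{Hoffman} and Zhao
\cite{Zhao}.

Kaneko and Zagier conjecture that the algebra of finite multiple zeta values
is isomorphic to the algebra of real ones modulo $\zeta(2)$, with $Z(k)$
corresponding to $\zeta(k)$. Together with the usual conjectures on real
multiple zeta values, this implies the following statement.

\begin{Conj}\label{conj}
The elements $1,Z(3),Z(5),Z(7),\dots$ of $\cA$ are linearly independent
over~$\Q$.
\end{Conj}

Even non-vanishing is a problem here. To say that $Z(k)\ne0$ is to say that
infinitely many primes $p$ do not divide the numerator of $B_{p-k}$; for
$k=3$ these are the non-Wolstenholme primes. This would hold for every odd
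$k\ge3$ if there were infinitely many regular primes. The question whether it
holds for a single $k$ is recorded as open in \cite{Kaneko}; see \cite{Seki}
for conditional results.

For comparison, let us recall what the methods based on linear forms give
for the real numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$, when $s$ is odd and
large:
\begin{itemize}
\item[$(i)$] they span a $\Q$-vector space of dimension at least
$\frac{1-o(1)}{1+\log2}\log s$ (Ball and Rivoal \cite{BR,Rivoal});
\item[$(ii)$] this dimension is in fact $\gg\sqrt{s/\log s}$ (Fischler
\cite{Fischler});
\item[$(iii)$] at least $2.78\sqrt{s\log\log s/\log s}$ of them are
irrational (Fischler, Lai, Sprang and Zudilin \cite{FLSZ}, after
\cite{FSZ,LY}).
\end{itemize}
Much stronger statements on the real values have recently been announced
(see \cite{Joint}). We do not use them, and we know of no way to transfer
linear independence from $\R$ to $\cA$.

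The aim of this paper is to prove an unconditional lower bound in $\cA$, with
exponent $2/3$.

\begin{Th}\label{th1}
For every sufficiently large odd integer $s$,
\[
\dim_\Q\Span_\Q\big(Z(3),Z(5),\dots,Z(s)\big)\ \ge\
\frac1{50}\Big(\frac s{\log s}\Big)^{2/3}.
\]
\end{Th}

In particular, the finite double zeta values span a space of infinite
dimension. The proof is insensitive to sets of primes of density zero, and so
it also gives the following statement on Bernoulli numbers.

\begin{Cor}\label{cor1}
For every sufficiently large $s$, there are at least
$\frac1{50}(s/\log s)^{2/3}$ odd integers $k\in[3,s]$ for which the primes
$p$ with $B_{p-k}\not\equiv0\pmod p$ have positive upper density.
\end{Cor}

These results do not prove Conjecture~\ref{conj}, and they do not exhibit any
specific $k$ with $Z(k)\neq0$.

\medskip

The text is organized as follows. In \S\ref{sec2} we state the main result,
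Theorem~\ref{th2}, and compare its proof with earlier constructions. In
\S\ref{sec3} we realize the $Z(k)$ as Taylor coefficients of polynomials over
$\F_p$. In \S\ref{sec4} we build a matrix from these coefficients and reduce
Theorem~\ref{th2} to a statement about its rank, Theorem~\ref{th3}. That
statement, in which no prime number occurs, is proved in \S\ref{sec5}.

\section{The statement along a set of primes}\label{sec2}

\subsection{Notation}

Let $\cP$ be an infinite set of primes and put
$\vartheta_\cP(x)=\sum_{p\in\cP,\,p\le x}\log p$. By the prime number
theorem, the upper density of $\cP$ among the primes is
\[
\delta(\cP)=\limsup_{x\to\infty}\frac{\vartheta_\cP(x)}x .
\]
We consider the quotient
$\cA_\cP=\big(\prod_{p\in\cP}\F_p\big)/\big(\bigoplus_{p\in\cP}\F_p\big)$ of
$\cA$, and keep the notation $Z(k)$ for the image of $Z(k)$. We also need the
Fermat quotient $q=(q_p\bmod p)_p$, where $q_p=(2^{p-1}-1)/p$. For $s\ge3$,
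let $D(\cP,s)$ be the dimension of the $\Q$-subspace of $\cA_\cP$ spanned by
\[
1,\qquad q,\qquad Z(k)\quad(3\le k\le s,\ k\text{ odd}).
\]

\subsection{Statement of the main result}

\begin{Th}\label{th2}
For every infinite set $\cP$ of primes and every integer $s\ge10$,
\[
D(\cP,s)\ \ge\ \Big(\frac{\delta(\cP)\,s}{320\,(2+\log s)}\Big)^{2/3}.
\]
\end{Th}

Since $320^{2/3}<47$, Theorem~\ref{th1} follows on taking for $\cP$ the set
of all primes.

To deduce Corollary~\ref{cor1}, let $I$ be the set of integers $k$ counted
there. For each odd $k\in[3,s]$ outside $I$, discard the primes with
$B_{p-k}\not\equiv0\pmod p$. The remaining set $\cP$ has density $1$, and
$D(\cP,s)\le\operatorname{Card}I+2$.

The theorem can also be read as an upper bound for a density. For instance,
the case $D(\cP,s)\le2$ gives the following.

\begin{Cor}
Let $s\ge10$ and let $r_3,r_5,\dots$ be rational numbers. The primes $p$ such
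that $B_{p-k}\equiv r_k\pmod p$ for all odd $k\in[3,s]$ have upper density at
most $906\,(2+\log s)/s$.
\end{Cor}

\subsection{Links with the constructions for real zeta values}

Several ingredients of the proof come from the study of $\zeta(k)$.

We multiply by a polynomial with simple zeros, and differentiate only
afterwards. This keeps the logarithm of the denominators proportional to
$\log s$ rather than to $s$. Such a saving is at the heart of Fischler's
paper \cite{Fischler}, which also uses alternating sums and a multiplicity
estimate.

The simultaneous use of the lattices $\frac1b\Z$ for many values of $b$ comes
from the elimination method of Fischler, Sprang and Zudilin \cite{FSZ} and of
Lai and Yu \cite{LY}. In those papers one polynomial vanishes on all the
lattices. Here each lattice has its own polynomials. To handle a space of
dimension $D$ at $n$ points, we then need about $\sqrt D$ lattices and
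polynomials of degree about $\sqrt D\,n$. This is the origin of the exponent
$2/3$.

Large determinants of linear forms have been studied by Brown \cite{Brown}.
Their ranks modulo primes are exploited in Fauzan's proof of the
irrationality of $\zeta(5)$; see the account in \cite{Lai}. Our determinant
is not small as a real number: the whole gain comes from its divisibility.

Finally, \S\ref{sec5} is a variant of Shidlovsky's lemma. We prove it by
counting the zeros and poles of a Wronskian, in the tradition of Chudnovsky
and of Bertrand and Beukers \cite{BB}.

No result of these papers is needed below. Apart from classical facts on
Bernoulli numbers and Euler polynomials, we only use the prime number
theorem.

\section{Euler polynomials modulo $p$}\label{sec3}

\subsection{Reminders}

The Euler polynomials are defined by
$2e^{tx}/(e^x+1)=\sum_nE_n(t)x^n/n!$. The polynomial $E_n$ has degree $n$ and
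coefficients in $\Z[1/2]$, and
\begin{gather*}
E_n(t)+E_n(t+1)=2t^n,\qquad E_n(t)=\sum_{a=0}^n\binom naE_{n-a}(0)\,t^a,\\
E_n(0)=2(1-2^{n+1})\frac{B_{n+1}}{n+1}.
\end{gather*}
For an odd prime $p$, let $F_p\in\F_p[t]$ be the reduction of
$(1-E_{p-1}(t))/2$. It has degree $p-1$ and satisfies
\begin{equation}\label{eqdiff}
F_p(t)+F_p(t+1)=1-t^{p-1}.
\end{equation}

\subsection{Expansion at the integers}

\begin{Lemma}\label{lemeuler}
Let $s\ge3$, let $p>s+1$ be a prime, and put
\[
\lambda^{(p)}(y)=-\frac12-q_p\,y-
\sum_{\substack{3\le a\le s\\ a\ \mathrm{odd}}}
(1-2^{1-a})\frac{B_{p-a}}a\,y^a\ \in\F_p[y].
\]
For $1\le k\le p$, we have in $\F_p[[y]]$
\[
F_p(k+y)\equiv(-1)^k\Big(\lambda^{(p)}(y)-\sum_{c=1}^{k-1}(-1)^c
\frac y{y+c}\Big)\pmod{y^{s+1}}.
\]
\end{Lemma}

\begin{proof}
We have $E_{p-1}(0)=0$, so $F_p(0)=1/2$. For $1\le a\le s$, the coefficient
of $y^a$ in $F_p(y)$ is the reduction of
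\[
-\binom{p-1}a(1-2^{p-a})\frac{B_{p-a}}{p-a}.
\]
For even $a$ it is $0$. For odd $a\ge3$ it is $-(1-2^{1-a})B_{p-a}/a$. For
$a=1$ it is $-q_p$, because $pB_{p-1}\equiv-1\pmod p$. Hence
$F_p(y)-1\equiv\lambda^{(p)}(y)\pmod{y^{s+1}}$.

By \eqref{eqdiff},
\[
F_p(k+y)=(-1)^k\Big(F_p(y)-\sum_{c=0}^{k-1}(-1)^c
\big(1-(y+c)^{p-1}\big)\Big).
\]
The term $c=0$ is congruent to $1$ modulo $y^{p-1}$. For $1\le c<p$ we have
$(y+c)^{p-1}=(y^p+c)/(y+c)$, so that
$1-(y+c)^{p-1}\equiv y/(y+c)\pmod{y^p}$.
\end{proof}

\section{A matrix of linear forms}\label{sec4}

\subsection{Notation}\label{sec41}

Let $D,B,\sigma,n$ be positive integers and let
$\lambda_0,\dots,\lambda_{D-1}\in\Q[y]$. We put
\[
L=5Bn,\qquad M=\sigma n,\qquad\cB=\{1,3,5,\dots,2B-1\},
\]
and note that $\sum_{b\in\cB}b=B^2$. For $k\ge1$ we define power series in
$\Q[[y]]$ by
\begin{align*}
\varphi_{0,k}(y)&=(-1)^k\Big(\lambda_0(y)-\sum_{c=1}^{k-1}(-1)^c
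\frac y{y+c}\Big),\\
\varphi_{i,k}(y)&=(-1)^k\lambda_i(y)\qquad(1\le i<D).
\end{align*}

We now define a rational matrix $\cM$. Its $DM$ rows are indexed by the
triples $(i,m,r)$ with $0\le i<D$, $1\le m\le n$ and $0\le r<\sigma$. It has
two kinds of columns.
\begin{itemize}
\item A column \emph{of the first kind} is indexed by $(b,j,a)$, with
$b\in\cB$, $0\le j<\sigma$ and $bn<a<L$. Its entry in row $(i,m,r)$ is the
coefficient of $\eps^r$ in
\[
\Big(\frac{\dd}{\dd\eps}\Big)^j
\Big[\binom{bm+b\eps}a\varphi_{i,bm}(b\eps)\Big].
\]
\item A column \emph{of the second kind} is indexed by $(e,a)$, with
$e\in\{0,1\}$ and $0\le a<L$. Its entry in row $(0,m,r)$ is the coefficient
of $\eps^r$ in $\eps^e\binom{m+\eps}a$. Its entries in the rows with $i\ge1$
are zero.
\end{itemize}
We denote by $\cM_i$ the block formed by the $M$ rows whose first index is
$i$.

\subsection{Statement in terms of rank}

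\begin{Th}\label{th3}
Assume that $\sigma\ge6$, $D\le B^2$ and $n>32\sigma^2B^2$. In any linear
combination of the rows of $\cM$ which is equal to zero, the rows of $\cM_0$
have coefficient zero.
\end{Th}

Nothing is assumed about the polynomials $\lambda_i$. In particular, the rows
of $\cM_1,\dots,\cM_{D-1}$ may be linearly dependent.

\subsection{Proof that Theorem \ref{th3} implies Theorem \ref{th2}}

Fix $\cP$ and $s\ge10$, and write $\delta=\delta(\cP)$ and $D=D(\cP,s)$.
Choose a basis $\xi_0=1,\xi_1,\dots,\xi_{D-1}$ of the space which defines
$D$. Represent each $\xi_i$ by a sequence of integers $(\xi_{i,p})_{p\in\cP}$,
with $\xi_{0,p}=1$. There are polynomials $\lambda_i\in\Q[y]$ such that
\begin{equation}\label{eqlambda}
\lambda^{(p)}(y)=\sum_{i=0}^{D-1}\xi_{i,p}\,\lambda_i(y)\quad
\text{in }\F_p[y]
\end{equation}
for all sufficiently large $p\in\cP$. Let $N_0$ be a common denominator of
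their coefficients. We form $\cM$ with these polynomials and with
\[
\sigma=\lfloor s/2\rfloor+1,\qquad B=\lceil\sqrt D\,\rceil .
\]
Thus $\sigma\ge6$, and $j+r\le s$ whenever $j,r<\sigma$. All these data are
now fixed, while $n$ tends to infinity.

We first bound the entries. Let $\Delta$ be the greatest common divisor of
$L!$ and $\operatorname{lcm}(1,\dots,L)^s$.

\begin{Lemma}\label{lemheight}
The matrix $N_0\Delta\cM$ has integer entries. For large $n$, their absolute
values are at most $\exp\big((1.8+\log s)L\big)$.
\end{Lemma}

\begin{proof}
Let $a\le L$ and $h\le s$, and let $\Pi$ be a product of $a-h$ out of $a$
consecutive integers. If $\ell$ is a prime and $\ell^\nu\le a$, at least
$\lfloor a/\ell^\nu\rfloor-h$ factors of $\Pi$ are divisible by $\ell^\nu$.
Hence $v_\ell(\Pi/a!)\ge-s\lfloor\log L/\log\ell\rfloor$. Since also
$v_\ell(\Pi/a!)\ge-v_\ell(L!)$, the number $\Delta\Pi/a!$ is an integer.

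For an integer $k$, the coefficient of $y^h$ in $\binom{k+y}a$ is a sum of
such quotients $\Pi/a!$. The same holds for $\binom{k+y}a\frac y{y+c}$ when
$1\le c<k<a$, because $y+c$ is then one of the $a$ factors of
$\binom{k+y}a$. An entry in a column of the first kind is
$b^{j+r}(j+r)!/r!$ times the coefficient of $y^{j+r}$ in
$\binom{k+y}a\varphi_{i,k}(y)$, where $k=bm<a$. This proves the first
assertion, for both kinds of columns.

For $|y|\le1/2$ we have $|\binom y\nu|\le1$ for every $\nu$. Vandermonde's
identity then gives $|\binom{k+y}a|\le2^k\le2^L$ for $1\le k\le L$. Moreover
$|y/(y+c)|\le1$ for $c\ge1$. By Cauchy's inequality, the entries of $\cM$ are
$O(L\,2^L)$.

The primes $\ell\le\sqrt L$ contribute at most $s\sqrt L\log L$ to
$\log\Delta$. For the other primes, $v_\ell(\Delta)\le\min(s,L/\ell)$. By the
prime number theorem,
\[
\log\Delta\le o(L)+s\sum_{\ell\le L/s}\log\ell
+L\sum_{L/s<\ell\le L}\frac{\log\ell}\ell=(1+\log s+o(1))L .
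\]
Since $1+\log2<1.8$, the lemma follows.
\end{proof}

The next lemma is the only place where the finite zeta values are used.

\begin{Lemma}\label{lemrank}
If $n$ is large, then for every $p\in\cP$ with $p>L$, the matrix
$\sum_i\xi_{i,p}\,\cM_i$ has $p$-integral entries, and its rank modulo $p$ is
at most $p+L$.
\end{Lemma}

\begin{proof}
For large $n$, every such $p$ exceeds $s+1$ and $N_0$ and satisfies
\eqref{eqlambda}. Consider the linear map $T\colon\F_p[t]\to\F_p^M$ which
sends a polynomial to its Taylor coefficients of orders $0,\dots,\sigma-1$ at
the points $1,\dots,n$. By Lemma~\ref{lemeuler} and \eqref{eqlambda}, the
column $(b,j,a)$ of $\sum_i\xi_{i,p}\cM_i$ is, modulo $p$, the image under
$T$ of
\[
\Big(\frac{\dd}{\dd t}\Big)^j\Big[\binom{bt}aF_p(bt)\Big].
\]
For $t=m+\eps$ we have $t-t^p=\eps-\eps^p$ in $\F_p[\eps]$. Therefore the
column $(e,a)$ is the image of $(t-t^p)^e\binom ta$. All these polynomials
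have degree less than $p+L$.
\end{proof}

We claim that
\begin{equation}\label{eqgoal}
\delta\sigma\le80\,DB\,(2+\log s).
\end{equation}
Since $\sigma\ge s/2$ and $B\le2\sqrt D$, this gives Theorem~\ref{th2}. The
claim is clear if $\delta\sigma<20B$. We may thus assume that
$\delta\sigma\ge20B$, that is, $L\le\delta M/4$.

Put $Y=N_0\Delta\cM_0$, and let $X$ be the matrix formed by the other rows of
$N_0\Delta\cM$. Let $\rho\le(D-1)M$ be the rank of $X$, and choose $\rho$
independent rows of $X$. By Theorem~\ref{th3}, these rows and the $M$ rows of
$Y$ are linearly independent. On a suitable set of $\rho+M$ columns, they
therefore have a non-zero determinant $\Theta'$.

Replace the $\rho$ chosen rows by a $\Z$-basis of the group generated by all
the rows of $X$, and keep the same columns. The new determinant $\Theta$ is a
non-zero integer which divides $\Theta'$. By Lemma~\ref{lemheight}, for large
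$n$,
\begin{equation}\label{equpper}
\log|\Theta|\le\log\big((DM)!\big)+DM(1.8+\log s)L\le DM(2+\log s)L .
\end{equation}

Let $p\in\cP$ with $L<p\le M/2$. Every row of $X$ is an integer combination
of the basis rows. So $\Theta$ does not change if we replace $Y$ by
$N_0\Delta\sum_i\xi_{i,p}\cM_i$. By Lemma~\ref{lemrank}, the resulting
integer square matrix has corank at least $M-p-L\ge M/4$ modulo $p$. Hence
$v_p(\Theta)\ge M/4$, and
\[
\log|\Theta|\ge\frac M4\Big(\vartheta_\cP(M/2)-\sum_{p\le L}\log p\Big).
\]
As $n$ varies, the numbers $M/2$ have bounded gaps. We can therefore let $n$
tend to infinity along a sequence on which
$\vartheta_\cP(M/2)=(\delta+o(1))M/2$. Since $L\le\delta M/4$, we obtain
along this sequence
\begin{equation}\label{eqlower}
\log|\Theta|\ge(\delta-o(1))\frac{M^2}{16}.
\end{equation}
As $M=\sigma n$ and $L=5Bn$, the inequalities \eqref{equpper} and
\eqref{eqlower} give \eqref{eqgoal}. Thus Theorem~\ref{th3} implies
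Theorem~\ref{th2}.

\section{Proof of Theorem \ref{th3}}\label{sec5}

Suppose that the rows of $\cM$ satisfy a linear relation with coefficients
$c_{i,m,r}$, and that some $c_{0,m,r}$ is non-zero. We shall construct
$B(\sigma-1)$ linearly independent functions which vanish to order at least
$L$ at the origin. They will lie in a space of dimension at most
$4\sigma B^2$, whose Wronskian cannot vanish to so high an order.

Throughout this section we write $\omega=\pi\sqrt{-1}$ and
$\partial=\dd/\dd t$.

\subsection{Translation in terms of partial fractions}

Put
\[
R_i(t)=\sum_{m=1}^n\sum_{r=0}^{\sigma-1}\frac{c_{i,m,r}}{(t-m)^{r+1}}.
\]
If $g=(g_m)_{1\le m\le n}$ is a family of germs, with $g_m$ holomorphic at
$t=m$, we write
\[
\langle R_i,g\rangle=\sum_{m=1}^n\Res_{t=m}R_i(t)g_m(t)
=\sum_{m,r}c_{i,m,r}\frac{g_m^{(r)}(m)}{r!}.
\]
A function of $t$ is identified with the family of its germs. We denote by
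$\eps$ the family $(t-m)_m$, by $\chi$ the family $((-1)^m)_m$, and by
$\psi_{i,b}$ the family $\big(\varphi_{i,bm}(b(t-m))\big)_m$.

The columns of the second kind show that $\langle R_0,\eps^eQ\rangle=0$ for
$e\in\{0,1\}$ and every polynomial $Q$ of degree less than $L$. In other
words, the entire functions
\[
H_e(v)=\langle R_0,\eps^e\exp(-tv)\rangle\qquad(e=0,1)
\]
satisfy
\begin{equation}\label{eqH}
H_0(v)=O(v^L)\quad\text{and}\quad H_1(v)=O(v^L)\qquad(v\to0).
\end{equation}
With $h_m(v)=\sum_rc_{0,m,r}(-v)^r/r!$, we have
$H_0(v)=\sum_mh_m(v)e^{-mv}$ and $H_1(v)=-\sum_mh_m'(v)e^{-mv}$. Some $h_m$
is non-zero, and a non-zero polynomial is not a constant multiple of its
derivative. Hence
\begin{equation}\label{eqnotprop}
H_0\notin\C H_1 .
\end{equation}

For $b\in\cB$ and $0\le j<\sigma$, consider the linear form
\[
\Lambda_{b,j}(P)=\sum_{i=0}^{D-1}
\big\langle R_i,(-\partial)^j(P\psi_{i,b})\big\rangle .
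\]
The polynomials $\binom{bt}a$ with $bn<a<L$ form a basis of the space of
polynomials of degree less than $L$ which vanish at $0,1/b,2/b,\dots,n$. The
columns of the first kind show that $\Lambda_{b,j}$ vanishes on this space.
So there are constants $\gamma_{b,j,k}$ such that
$\Lambda_{b,j}(P)=\sum_{k=0}^{bn}\gamma_{b,j,k}P(k/b)$ whenever $\deg P<L$.
Expanding $e^{-tu}$ in powers of $u$, we get
\[
\Lambda_{b,j}(e^{-tu})=\sum_{k=0}^{bn}\gamma_{b,j,k}\,e^{-ku/b}+O(u^L)
\qquad(u\to0).
\]
Now use the identity
\[
e^{-tu}(-\partial)^j\psi=\sum_{c=0}^j\binom jc(-u)^{j-c}
(-\partial)^c(e^{-tu}\psi),
\]
and put $\Gamma_{b,j,k}(u)=\sum_{c=0}^j\binom jc(-u)^{j-c}\gamma_{b,c,k}$.
We obtain
\begin{equation}\label{eqvanish}
\sum_{i=0}^{D-1}\big\langle R_i,e^{-tu}(-\partial)^j\psi_{i,b}\big\rangle
-\sum_{k=0}^{bn}\Gamma_{b,j,k}(u)\,e^{-ku/b}=O(u^L).
\end{equation}

\subsection{Functions with a zero of high order}

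Let $\cU_0$ be the complex vector space spanned by the entire functions
\[
u\longmapsto\langle R_i,\chi\,\eps^he^{-tu}\rangle\qquad
(0\le i<D,\ 0\le h<\sigma).
\]
The poles of $R_i$ have order at most $\sigma$. So $\cU_0$ contains
$\langle R_i,\chi\,g(\eps)e^{-tu}\rangle$ for every power series $g$ which
does not depend on $m$. For an integer $N$ we have
$e^{N\omega t}=\chi^Ne^{N\omega\eps}$. It follows that $\cU_0$ is stable
under the translation $u\mapsto u+2\omega$, and that
\begin{equation}\label{eqshift}
H_e(u-N\omega)\in\cU_0\qquad\text{for every odd }N .
\end{equation}

Let $\beta(x)=\sum_{c\ge0}(-1)^c/(x+c)$. From the definition of
$\varphi_{0,k}$ we get
\[
\varphi_{0,k}(y)=y\,\beta(k+y)+(-1)^k\Big(\lambda_0(y)
-y\sum_{c\ge1}\frac{(-1)^c}{y+c}\Big).
\]
Since $b$ is odd, $(-1)^{bm}=(-1)^m$. Hence the families
$\psi_{0,b}-\eps\,b\beta(bt)$ and $\psi_{i,b}$ for $i\ge1$ all have the form
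$\chi\,g(\eps)$. Modulo $\cU_0$, the first sum in \eqref{eqvanish} is
therefore equal to
\begin{equation}\label{eqmain}
\big\langle R_0,e^{-tu}(-\partial)^j\big(\eps\,b\beta(bt)\big)\big\rangle .
\end{equation}
For $\Re t>0$ we have
\[
b\beta(bt)=\int_0^\infty\frac{e^{-tw}\,\dd w}{1+e^{-w/b}},\qquad
(-\partial)^j(\eps\,e^{-tw})=(w^j\eps-jw^{j-1})e^{-tw}.
\]
Putting $v=u+w$, we see that for real $u$ the quantity \eqref{eqmain} equals
\[
\int_u^\infty\frac{(v-u)^jH_1(v)-j(v-u)^{j-1}H_0(v)}{1+e^{(u-v)/b}}\,\dd v .
\]
By \eqref{eqH}, replacing the lower limit $u$ by $0$ changes this integral by
$O(u^L)$. We are thus led to define
\[
C_{b,j}(u)=\int_0^\infty
\frac{(v-u)^jH_1(v)-j(v-u)^{j-1}H_0(v)}{1+e^{(u-v)/b}}\,\dd v .
\]
The functions $H_e$ decrease exponentially at $+\infty$, so $C_{b,j}$ is
holomorphic on the connected open set
\[
\Omega=\C\setminus\bigcup_{N\text{ odd}}\big(N\omega+\R_{\ge0}\big),
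\]
which contains $0$. We have proved the following.

\begin{Lemma}\label{lemf}
For $b\in\cB$ and $0\le j<\sigma$, there is $U_{b,j}\in\cU_0$ such that
\[
f_{b,j}(u)=C_{b,j}(u)+U_{b,j}(u)-\sum_{k=0}^{bn}\Gamma_{b,j,k}(u)\,e^{-ku/b}
\]
vanishes to order at least $L$ at $u=0$.
\end{Lemma}

\subsection{A space stable under monodromy}

For $0\le\theta<1$ put $K_\theta(w)=e^{\theta w}/(1+e^w)$. For odd $b$,
\begin{equation}\label{eqkernel}
\frac1{1+e^{w/b}}=\sum_{\kappa=0}^{b-1}(-1)^\kappa K_{\kappa/b}(w).
\end{equation}
Let $\cU$ be the space of holomorphic functions on $\Omega$ spanned by
$\cU_0$ and by the functions
\begin{align*}
I_{b,\kappa,j,e}(u)&=\int_0^\infty(v-u)^jH_e(v)\,K_{\kappa/b}(u-v)\,\dd v,\\
G_{b,\kappa,j}(u)&=\sum_{\substack{0\le k\le bn\\ k\equiv\kappa\bmod b}}
\Gamma_{b,j,k}(u)\,e^{-ku/b},
\end{align*}
where $b\in\cB$, $0\le\kappa<b$, $0\le j<\sigma$ and $e\in\{0,1\}$. By
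\eqref{eqkernel}, it contains every $f_{b,j}$. Its dimension $\mu$ satisfies
\begin{equation}\label{eqmu}
\mu\le D\sigma+3\sigma\sum_{b\in\cB}b\le4\sigma B^2 .
\end{equation}

The space $\cU$ is stable under $u\mapsto u+2\omega$. We already know this
for $\cU_0$. For the functions $I$ it follows from the binomial formula and
from $K_\theta(w+2\omega)=e^{2\omega\theta}K_\theta(w)$. For the functions
$G$ it follows from
\[
\Gamma_{b,j,k}(u+2\omega)=\sum_{c=0}^j\binom jc(-2\omega)^{j-c}\,
\Gamma_{b,c,k}(u),
\]
since $e^{-2\omega k/b}$ depends only on $k$ modulo $b$.

\begin{Lemma}\label{lemlog}
Let $N$ be odd. For each $f\in\cU$ there is a unique $J_Nf\in\cU_0$ such that
\[
f(u)+(J_Nf)(u)\log(N\omega-u)
\]
extends holomorphically to a neighbourhood of $N\omega+\R_{\ge0}$, where
$\log$ is the principal branch. The map $J_N$ is linear and vanishes on
$\cU_0$. We have $J_Nf_{b,j}=0$ if $b\nmid N$, and
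\[
(J_Nf_{b,j})(u)=b\Big((-N\omega)^jH_1(u-N\omega)
-j(-N\omega)^{j-1}H_0(u-N\omega)\Big)\quad\text{if }b\mid N .
\]
\end{Lemma}

\begin{proof}
The function $J_Nf$ is determined by the jump of $f$ across the half-line.
This gives uniqueness and linearity, and $J_Nf=0$ when $f$ is entire.

Let $f=I_{b,\kappa,j,e}$. As a function of $v$, the integrand has at most a
simple pole at $v=u-N\omega$, with residue
\[
g(u)=\exp(N\omega\kappa/b)\,(-N\omega)^jH_e(u-N\omega).
\]
By \eqref{eqshift}, $g\in\cU_0$. Let $A>0$, and restrict $u$ to the region
$\Re u<A$, $|\Im(u-N\omega)|<1$. The integral over $[A,\infty)$ is
holomorphic there. So is the integral over $[0,A]$, once we subtract
$g(u)/(v-u+N\omega)$ from the integrand. The subtracted term integrates to
\[
g(u)\big(\log(A+N\omega-u)-\log(N\omega-u)\big),
\]
and the first logarithm is holomorphic in the region. Hence $J_Nf=g$.

Finally, $-e^{N\omega/b}$ is a $b$-th root of unity, equal to $1$ if and only
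if $b\mid N$. So $\sum_{\kappa=0}^{b-1}(-1)^\kappa e^{N\omega\kappa/b}$ is
$b$ if $b\mid N$, and $0$ otherwise. The formula for $J_Nf_{b,j}$ now follows
from \eqref{eqkernel}.
\end{proof}

\begin{Lemma}\label{lemindep}
The $B(\sigma-1)$ functions $f_{b,j}$, with $b\in\cB$ and $1\le j<\sigma$,
are linearly independent over $\C$.
\end{Lemma}

\begin{proof}
Suppose that $\sum_{b,j}x_{b,j}f_{b,j}=0$, and put
$P_b(w)=b\sum_{j\ge1}x_{b,j}w^j$. Applying $J_N$ gives
\[
\Big(\sum_{b\in\cB,\ b\mid N}P_b(-N\omega)\Big)H_1
=\Big(\sum_{b\in\cB,\ b\mid N}P_b'(-N\omega)\Big)H_0 .
\]
By \eqref{eqnotprop}, the sum on the right vanishes for every odd $N$.

If the $P_b$ are not all zero, let $b_0$ be the smallest $b$ with $P_b\ne0$.
Take $N=b_0\ell$, where $\ell>2B$ is a prime. The elements of $\cB$ which
divide $N$ are the divisors of $b_0$, so $P_{b_0}'(-b_0\ell\omega)=0$. This
holds for infinitely many $\ell$, and therefore $P_{b_0}$ is constant. Since
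$P_{b_0}(0)=0$, we get $P_{b_0}=0$, a contradiction.
\end{proof}

\subsection{The Wronskian}

Let $g_1,\dots,g_\mu$ be a basis of $\cU$, and let
$W=\det\big(g_a^{(c)}\big)_{0\le c<\mu,\ 1\le a\le\mu}$ be its Wronskian. It
is not identically zero, because $\Omega$ is connected. Up to a constant
factor, it does not depend on the basis.

\begin{Lemma}\label{lemW}
We have $\ord_{u=0}W\le\mu n+\mu^2/2$.
\end{Lemma}

\begin{proof}
\emph{Continuation.} By Lemma~\ref{lemlog}, analytic continuation across the
open half-line $N\omega+\R_{>0}$ acts on $\cU$ by $1\pm2\omega J_N$. Since
$J_N^2=0$, this map has determinant $1$. So $W$ extends to a single-valued
holomorphic function outside the points $N\omega$ with $N$ odd. Near such a
point, the same lemma gives
\[
g_a^{(c)}(u)=O\big(|u-N\omega|^{-c}\,\big|\log|u-N\omega|\big|\big).
\]
Thus $W$ has there a pole of order at most $\mu(\mu-1)/2$.

\emph{Periodicity.} Translation by $2\omega$ is an automorphism of $\cU$.
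Write its determinant as $e^{2\omega\alpha}$, with $\alpha\in\C$. Then
\[
W(u)=e^{\alpha u}\,w(e^u),
\]
where $w$ is meromorphic on $\C\setminus\{0\}$. The only possible pole of $w$
is at $-1$, and it has order at most $\mu^2/2$.

\emph{Growth.} We work in the strip $|\Im u|<\pi$, and the constants $C$ may
depend on all the data. We claim that every $f\in\cU$, and each of its
derivatives, is
\[
O\big(|u|^Ce^{-n\Re u}\big)\ \text{ as }\Re u\to-\infty,\qquad
O\big(|u|^C\big)\ \text{ as }\Re u\to+\infty .
\]
This is clear for the elements of $\cU_0$ and for the functions $G$: they are
sums of polynomials multiplied by exponentials $e^{-xu}$ with $0\le x\le n$.

For the functions $I$, note that $K_\theta$ and its derivatives are bounded
on $\R$ and on the region $|\Re w|\ge1$. Moreover $H_e(v)=O(e^{-\Re v/2})$
for $\Re v\ge0$ and $|\Im v|\le\pi$. If $\Re u\le-1$, the defining integral
and its derivatives are therefore $O(|u|^C)$. If $\Re u\ge1$, we move the
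path of integration so that it runs vertically from $0$ to height $\Im u$,
and then horizontally to the right. No pole is crossed, because the poles lie
at heights $\Im u+N\pi$ with $N$ odd. On the new path, either
$\Re(u-v)\ge1$ or $u-v$ is real. We obtain the bound $O(|u|^C)$ again, and
the claim is proved.

By continuity, the resulting bounds for $W$ hold on the closed strip. Hence
\[
w(x)=O\big(|x|^{-\mu n-\Re\alpha}\,\big|\log|x|\big|^C\big)\quad(x\to0),
\qquad
w(x)=O\big(|x|^{-\Re\alpha}\,(\log|x|)^C\big)\quad(x\to\infty).
\]
So $w$ is a non-zero rational function, with
$\ord_0w\ge-\mu n-\Re\alpha$ and $\ord_\infty w\ge\Re\alpha$. The orders of
$w$ at all points of the Riemann sphere add up to zero. It follows that
$\ord_1w\le\mu n+\mu^2/2$, and $\ord_1w=\ord_{u=0}W$.
\end{proof}

We can now conclude. By Lemma~\ref{lemindep}, we may choose a basis of $\cU$
which contains the $B(\sigma-1)$ functions $f_{b,j}$ with $j\ge1$. By
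Lemma~\ref{lemf}, each of the corresponding columns of the Wronskian matrix
vanishes to order at least $L-\mu$ at $0$. Lemma~\ref{lemW} then gives
\[
B(\sigma-1)(L-\mu)\le\mu n+\mu^2/2 .
\]
Here $L=5Bn$ and $B(\sigma-1)\le\mu$. Using \eqref{eqmu}, we obtain
\[
5B^2(\sigma-1)\,n\le4\sigma B^2n+2\mu^2\le4\sigma B^2n+32\sigma^2B^4,
\]
that is, $(\sigma-5)\,n\le32\sigma^2B^2$. This contradicts the assumptions
$\sigma\ge6$ and $n>32\sigma^2B^2$. Theorem~\ref{th3} is proved, and with it
Theorems \ref{th2} and~\ref{th1}. \qed

\end{document}
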